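\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{df}{Definition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\oS}{\overline{S}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\gs}{\mathbf{s}}
\newcommand{\grho}{\boldsymbol{\rho}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}

\title{Le Cam's Bound for Quantum States:\\ A Rho-Posterior Measurement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We are given $n$ copies of an unknown quantum state and a model for it. For
probability distributions, Le Cam and Birg\'e showed that the Hellinger risk is
controlled by the local metric entropy of the model. We prove the same statement
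for quantum states in Bures distance, with universal constants, for any model on
any separable Hilbert space. A model of Le Cam dimension $D$ can thus be estimated
with squared risk $O((1+D)/n)$. Every convex model with $p$ parameters can be
estimated with squared risk $O(p/n)$, which is the right order. Earlier general
bounds were in trace distance, and were either quadratic in the global entropy or
dependent on the dimension of the space. Our estimator is the outcome of a single
measurement, a non-commutative version of the $\rho$-posterior of Baraud and
Birg\'e. It tolerates misspecification as well as non-identical or corrupted
copies, adapts over collections of models and barely disturbs the sample.
\end{abstract}

\section{Introduction}
This paper deals with the estimation of a quantum state within an arbitrary
statistical model. For probability distributions, the general theory is due to
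Le Cam (1973) and Birg\'e (1983, 2006). Let the \emph{local entropy} $H(r)$ of a
model be the logarithm of the largest number of its points whose mutual Hellinger
distances lie between $r/2$ and $2r$. Then an accuracy of order $\eps$ is reached
with a sample size of order
\begin{equation}\label{eq-nstar}
n^\star(\eps)=\sup_{r\ge\eps}\frac{1+H(r)}{r^2},
\end{equation}
and a misspecified model only adds its distance to the truth. If $H$ is bounded by
$D$, the squared risk is of order $(1+D)/n$, with no logarithmic factor. We show
that all this remains true when distributions are replaced by density operators
and the Hellinger distance by the Bures distance.

The classical proof runs a test between each pair of candidates, always on the
same sample. This fails already for the three qubit states $t_j=(I+\sigma_j/2)/2$,
where the $\sigma_j$ are the Pauli matrices. The best test between $t_1$ and $t_2$
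measures $\sigma_1-\sigma_2$, the best one between $t_1$ and $t_3$ measures
$\sigma_1-\sigma_3$, and these observables do not commute. Nor can one reduce to
classical data by measuring the copies one at a time. The set of all states on
$\mathbb{C}^d$ has $D$ of order $d^2$, while such procedures need of order
$d^3/\eps^2$ copies (Chen \emph{et al.}, 2023).

Optimal non-asymptotic bounds are known for particular models, mostly through
representation theory. For states of rank $k$ on $\mathbb{C}^d$, the sample size
$kd/\eps^2$ was obtained in trace distance by O'Donnell and Wright (2016). In Bures
distance it was obtained by Haah \emph{et al.}\ (2017) up to a logarithm, and
without it by Pelecanos, Spilecki and Wright (2025). Covariant states are treated
by Yoshida \emph{et al.}\ (2026). Models made of pure states can be handled with
classical shadows (Huang, Kueng and Preskill, 2020). For smooth models there is an
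asymptotic theory, see Gill (2005), but it does not say how large $n$ must be.

For general models of mixed states, B\u{a}descu and O'Donnell (2024) put forward
the goal of learning from $\log m\cdot\operatorname{polylog}d$ copies, where $m$ is
the cardinality of a cover in trace distance. They obtained
$\widetilde O(\eps^{-2}\log^3m)$ and reduced the question to shadow tomography.
Through this reduction, the best bounds we know of are $O(\eps^{-2}\log^2m)$
(Jeronimo, Huang and Liu, 2026; Grewal \emph{et al.}, 2026) and
$O(\eps^{-3}\log m\sqrt{\log d})$ (Chen \emph{et al.}, 2026). Both concern the trace
distance, and converting them to the Bures distance replaces $\eps$ by $\eps^2$.
For a model with $p$ parameters, the dimension-free bound is at least quadratic in
$p$. The order $\eps^{-2}\log m$ was available when the candidates are well
separated (Harrow and Winter, 2012; B\u{a}descu and O'Donnell, 2024), but this does
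not cover a state lying between the points of a net.

Our starting point is the $\rho$-posterior of Baraud and Birg\'e (2020), which
builds on Baraud, Birg\'e and Sart (2017). They replace the log-likelihood ratio of
two densities $t,u$ by
\[
\Psi(t,u)=\sum_{k=1}^n\psi\Bigl(\sqrt{u/t}\,(X_k)\Bigr),
\qquad\psi(x)=\frac{x-1}{x+1},
\]
and reweight a prior $\pi$ by $\exp[-\beta\sup_u\Psi(t,u)]$. For them, the
boundedness of $\psi$ brings robustness. Here it also limits the influence of each
copy, and this allows all the tests to share one sample. We turn $\Psi(t,u)$ into
an operator $\Psi_{tu}$ and use the weights
\begin{equation}\label{eq-W}
W_t=A_t^{-1/2},\qquad A_t=\sum_u\pi(u)\exp[2\beta\Psi_{tu}],
\end{equation}
in which the supremum has become an exponential average. After normalization these
weights define a measurement, with the following features.

\smallskip
\noindent--- Its risk is bounded by that of an ideal Gibbs distribution centred at
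the true state. No relative entropy appears, and the constants are universal.

\smallskip
\noindent--- For a suitable prior it achieves \eqref{eq-nstar}. This order is
optimal for every model of well-conditioned states and, when $n$ is large, for
every convex model in finite dimension.

\smallskip
\noindent--- The guarantee holds for any joint state of the $n$ systems, up to a
term which measures its distance to a product state.

\smallskip
\noindent--- For a correct model of dimension $D$, the total disturbance of the
sample amounts to $O(1+D)$ copies, however large $n$ is.

\smallskip
Several ingredients come from elsewhere. The operator playing the part of
$\sqrt{u/t}$ is that of Fuchs and Caves (1995). Gibbs averages over the competitor
$u$ were used by Baraud (2024) and Khribch and Alquier (2026), and our complexity
term is a localized one in the sense of Catoni (2007). The normalization is the one
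introduced by Beigi and Tomamichel (2023) for channel coding. The link between
small influence and small disturbance is due to Aaronson and Rothblum (2019). We
measure disturbance with the number operator of Pickl (2011), as Chen
\emph{et al.}\ (2026) do for shadow tomography. Our main addition is an exact
formula for the derivative of the measurement with respect to one copy
(Lemma~\ref{lem-der}). It bounds the disturbance by the \emph{variance} of the
tests that are actually drawn, which is what the Bures distance and the local
entropy require. Gibbs posteriors were used in tomography by Mai and Alquier
(2017), but on the classical outcomes of fixed measurements.

Our bounds hold in expectation. Unlike Baraud and Birg\'e, we do not obtain
exponential deviation inequalities, and raising the confidence to $1-\delta$ by
repetition multiplies the sample size by $\log(1/\delta)$. The constants are large
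and we make no claim of computational efficiency.

Section~\ref{N} sets the framework and defines the measurement. Section~\ref{F}
gives the local entropy bound and some examples. The general risk bound is stated
in Section~\ref{M} and its complexity term is studied in Section~\ref{U}. Lower
bounds are in Section~\ref{L} and model selection in Section~\ref{MS}. The last two
sections contain the proofs.

\section{Framework and notations}\label{N}
\subsection{States and distances}
Let $\cH$ be a separable Hilbert space. A \emph{state} is a positive operator of
trace one. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and
Hilbert--Schmidt norms, and $\preceq$ for the order on self-adjoint operators.
Scalars stand for multiples of the identity. The letter $C$ denotes universal
constants which may change from line to line.

The Bures distance is given by $b^2(s,t)=2-2\|s^{1/2}t^{1/2}\|_1$. For commuting
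states it is the Hellinger distance, up to normalization. We use the following
standard facts (Uhlmann, 1976; Watrous, 2018, Chapter~3). The function $b$ is a
distance and does not increase under channels. Its square is jointly convex and
subadditive under tensor products, and $b^2(s,t)\le\|s-t\|_1\le2b(s,t)$. Finally,
for any $X$ such that $XX^*=t$,
\begin{equation}\label{eq-uhl}
b(s,t)=\inf\{\|U-X\|_2:\ UU^*=s\}.
\end{equation}

For $n$-tuples of states we set
\[
b^2(\gs,\mathbf{t})=\frac1n\sum_{k=1}^nb^2(s_k,t_k),
\]
and we identify a state $s$ with $(s,\dots,s)$. The closed ball of centre $\gs$ and
radius $r$ is $\sB(\gs,r)$. A \emph{model} $\oS$ is a nonempty set of $n$-tuples,
for instance a set of states.

\subsection{The sample}
The sample is a state $\grho$ on $\cH^{\otimes n}$. An estimator is a finite family
$(M_t)$ of positive operators with sum $I$. It returns $\widehat t=t$ with
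probability $\Tr(\grho M_t)$, and $\E_{\grho}$ denotes the corresponding
expectation. The basic case is $\grho=s^{\otimes n}$, but we allow any $\grho$.

Given $\gs$, let $\xi_k\in\cH\otimes\cH$ be a purification of $s_k$. Let
$Q_k=I-|\xi_k\rangle\langle\xi_k|$ act on the $k$-th factor of
$(\cH\otimes\cH)^{\otimes n}$, and set
\[
\sN=\sum_{k=1}^nQ_k,\qquad w^2(\grho,\gs)=\frac1n\inf_\omega\Tr(\omega\sN),
\]
where $\omega$ runs over the states on $(\cH\otimes\cH)^{\otimes n}$ with marginal
$\grho$. Thus $w(s_1\otimes\dots\otimes s_n,\gs)=0$. Taking for $\omega$ a product
of purifications and using \eqref{eq-uhl} gives
\begin{equation}\label{eq-w}
w^2(\rho_1\otimes\dots\otimes\rho_n,\gs)\le\frac1n\sum_{k=1}^nb^2(\rho_k,s_k).
\end{equation}
Moreover, an arbitrary channel acting on $j$ of the $n$ systems increases $w^2$ by
at most $j/n$, since it leaves the other terms of $\Tr(\omega\sN)$ unchanged.

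\subsection{Tests between two states}
If $t$ and $u$ have the same finite-dimensional support, the equation
$\Gamma t\Gamma=u$ has a unique positive solution on this support, namely
$\Gamma=t^{-1/2}(t^{1/2}ut^{1/2})^{1/2}t^{-1/2}$. It equals $\sqrt{u/t}$ when $t$ and
$u$ commute. We set $\psi_{tu}=\psi(\Gamma)$ on the support and $\psi_{tu}=0$ on its
orthogonal complement. Other pairs are treated by a limiting argument.

\begin{prop}\label{prop-test}
There are self-adjoint operators $\psi_{tu}=-\psi_{ut}$ of norm at most one such
that, for all states $s,t,u$,
\[
\Tr(s\psi_{tu})\le10\,b^2(s,t)-\tfrac1{16}b^2(s,u),\qquad
\Tr(s\psi_{tu}^2)\le5\bigl[b^2(s,t)+b^2(s,u)\bigr].
\]
\end{prop}

These are the analogues of the two inequalities on which $\rho$-estimation rests.

\subsection{The $\rho$-posterior measurement}
Throughout the paper,
\begin{equation}\label{eq-const}
\beta=10^{-5},\qquad\gamma=\beta/64,\qquad c_0=32/\gamma .
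\end{equation}
Let $T$ be a finite family of $n$-tuples and $\pi$ a prior which charges every
point of $T$. For $t,u\in T$, let $\psi^{(k)}_{tu}$ be the operator $\psi_{t_ku_k}$
acting on the $k$-th system, and let $\Psi_{tu}=\sum_k\psi^{(k)}_{tu}$. Define $A_t$
and $W_t$ by \eqref{eq-W}, and set $W=\sum_t\pi(t)W_t$. The operators $A_t$, $W_t$
and $W$ are bounded, positive and invertible.

\begin{df}
The \emph{$\rho$-posterior measurement} associated with $\pi$ is
\[
M_t=\pi(t)\int_0^\infty(W+\mu)^{-1}W_t(W+\mu)^{-1}\,d\mu,\qquad t\in T.
\]
\end{df}

Since $\int_0^\infty x(x+\mu)^{-2}d\mu=1$ for $x>0$, the $M_t$ add up to $I$. When
all the states commute, $M_t=\pi(t)W_t/W$. The measurement then amounts to drawing
$\widehat t$ from a $\rho$-posterior in which the supremum has been smoothed.

\section{A first look at what the measurement achieves}\label{F}
\subsection{Arbitrary models}
For a model $\oS$ and $r>0$, set
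\[
H(r)=\log\sup\bigl\{|A|:\ A\subset\oS,\ r/2<b(t,u)\le2r
\text{ for all }t\ne u\text{ in }A\bigr\}.
\]
Define $n^\star(\eps)$ by \eqref{eq-nstar}, and call $D=\sup_rH(r)$ the \emph{Le Cam
dimension} of $\oS$.

\begin{thm}\label{thm-lecam}
If $n\ge c_0\,n^\star(\eps)$, there is a prior on a finite subset of $\oS$ whose
$\rho$-posterior measurement satisfies, for all $\grho$ and $\gs$,
\[
\E_{\grho}\bigl[b^2(\gs,\widehat t\,)\bigr]\le
C\bigl[b^2(\gs,\oS)+\eps^2+w^2(\grho,\gs)\bigr].
\]
In particular, if $D<\infty$, one can choose $\eps$ so that, for every state $s$,
\[
\E_{s^{\otimes n}}\bigl[b^2(s,\widehat t\,)\bigr]\le
C\Bigl[b^2(s,\oS)+\frac{1+D}{n}\Bigr].
\]
\end{thm}

The second bound follows from the first with $\eps^2=c_0(1+D)/n$. Here are three
illustrations.

i) If $\oS$ consists of $m\ge2$ arbitrary states, then $D\le\log m$. One can
therefore select among them at the rate $(\log m)/n$ in infidelity, without any
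separation or realizability assumption.

ii) If $\oS$ can be covered by $\exp[ar^{-v}]$ balls of radius $r$ for all $r>0$,
then $H(r)\le a(r/4)^{-v}$. The squared risk over $\oS$ is then
$O(n^{-2/(2+v)})$, which is the classical nonparametric rate.

iii) Let $t_\theta$, $\theta\in[0,1]^p$, be the output of a circuit made of $p$ gates
$e^{i\theta_jP_j}$, with $P_j$ self-adjoint of norm at most one, interleaved with
known noise channels. By \eqref{eq-uhl} and the monotonicity of $b$, we have
$b(t_\theta,t_{\theta'})\le\sum_j|\theta_j-\theta_j'|$. A regular grid gives
$H(r)\le p\log(1+2p/r)$, hence a squared risk $O(p\log(epn)/n)$, whatever the number
of qubits.

\subsection{Convex models}
\begin{prop}\label{prop-dim}
A convex model of affine dimension $p$ satisfies $D\le p\log64$. The set of states
of rank at most $k$ on $\mathbb{C}^d$ satisfies $D\le2kd\log9$.
\end{prop}

For mixtures of probability densities, a bound of the first kind was obtained by
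Compton \emph{et al.}\ (2026).

\begin{cor}\label{cor-conv}
For any convex model $\oS$ of affine dimension $p\ge1$, there is a measurement such
that, for all $\grho$ and $\gs$,
\[
\E_{\grho}\bigl[b^2(\gs,\widehat t\,)\bigr]\le
C\Bigl[b^2(\gs,\oS)+\frac pn+w^2(\grho,\gs)\Bigr].
\]
\end{cor}

No assumption is made on the spectra or on the supports of the states. The
corollary covers mixtures of $p+1$ known states and all models defined by linear
constraints. For the set of all states on $\mathbb{C}^d$ it recovers the optimal
rate $d^2/n$, without representation theory. It also applies to regression. If a
channel from a convex family $\{\Lambda_\theta\}$ of dimension $p$ acts on known
inputs $x_1,\dots,x_n$, the tuples $(\Lambda_\theta(x_k))_k$ form a convex model.
The outputs are then estimated at the rate $p/n$, whatever the design.

\section{The main result}\label{M}
The risk of the measurement depends on the prior through one quantity. Given an
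$n$-tuple $\gs$, let
\[
\pi_{\gs}(t)=\frac{\pi(t)\exp[-\gamma nb^2(\gs,t)]}{Z},\qquad
\eta_\pi^2(\gs)=\sum_{t\in T}\pi_{\gs}(t)\,b^2(\gs,t),
\]
where $Z$ is the normalizing constant. This is the risk of a Gibbs distribution
built with exact knowledge of $\gs$. It only involves distances.

\begin{thm}\label{thm-main}
For every prior $\pi$ on a finite family $T$, every state $\grho$ on
$\cH^{\otimes n}$ and every $n$-tuple $\gs$,
\begin{equation}\label{eq-main}
\E_{\grho}\bigl[b^2(\gs,\widehat t\,)\bigr]\le
2\cdot10^3\,\eta_\pi^2(\gs)+10^5\,w^2(\grho,\gs).
\end{equation}
Moreover, the measurement has an implementation, independent of $\grho$ and $\gs$,
such that the state $\grho'$ of the $n$ systems after the measurement, averaged
over the outcomes, satisfies
\begin{equation}\label{eq-gentle}
w^2(\grho',\gs)\le3\,w^2(\grho,\gs)+\eta_\pi^2(\gs)/80 .
\end{equation}
\end{thm}

The reference point $\gs$ is arbitrary. When $\grho=s^{\otimes n}$, we may take it
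to be any $t\in T$. Then \eqref{eq-w} and the triangle inequality give
\[
\E_{s^{\otimes n}}\bigl[b^2(s,\widehat t\,)\bigr]\le
C\min_{t\in T}\bigl[b^2(s,t)+\eta_\pi^2(t)\bigr].
\]
It is therefore enough that the prior behave well around some point close to $s$,
as in Theorem~1 of Baraud and Birg\'e (2020). No separate entropy term is needed.

\section{Upper bounds for $\eta_\pi(\gs)$}\label{U}
Let $Z(a)=\sum_t\pi(t)\exp[-anb^2(\gs,t)]$. The function $\log Z$ is convex and its
derivative at $\gamma$ is $-n\eta_\pi^2(\gs)$. Hence
\begin{equation}\label{eq-eta}
\eta_\pi^2(\gs)\le\frac{2}{\gamma n}\log\frac{Z(\gamma/2)}{Z(\gamma)} .
\end{equation}
This leads to the two usual conditions of Bayesian nonparametrics.

\begin{prop}\label{prop-eta}
Let $r>0$ and write $\sB(r)$ for $\sB(\gs,r)$.

a) We always have
$\eta_\pi^2(\gs)\le2r^2+2(\gamma n)^{-1}\log[1/\pi(\sB(r))]$.

b) If $\gamma nr^2\ge1$ and $\pi(\sB(2r'))\le\exp[\gamma nr'^2/8]\,\pi(\sB(r'))$ for
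all $r'\ge r$, then $\eta_\pi(\gs)\le2r$.
\end{prop}

\begin{proof}
We have $Z(\gamma)\ge e^{-\gamma nr^2}\pi(\sB(r))$ and $Z(\gamma/2)\le1$, which gives
a). In case b), iterating the assumption yields
$\pi(\sB(2^{j+1}r))\le\exp[4^j\gamma nr^2/6]\,\pi(\sB(r))$ for $j\ge0$. Summing over
dyadic shells,
\[
Z(\gamma/2)\le\pi(\sB(r))\Bigl[1+\sum_{j\ge0}e^{-4^j\gamma nr^2/3}\Bigr]
\le2\pi(\sB(r)),
\]
and we conclude by \eqref{eq-eta}.
\end{proof}

\section{Lower bounds}\label{L}
In this section $\oS$ is a set of states on $\mathbb{C}^d$ and
\[
\mathcal R_n(\oS)=\inf_{\widehat s}\sup_{s\in\oS}
\E_{s^{\otimes n}}[b^2(s,\widehat s\,)],
\]
the infimum being over all measurements whose outcomes are states. As in the
classical theory, local entropy cannot be necessary for every model, since a family
of orthogonal states is identified from one copy. It is necessary when the relative
entropy $\KL(t\|u)=\Tr t(\log t-\log u)$ is comparable to $b^2$.

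\begin{prop}\label{prop-fano}
Assume that $\KL(t\|u)\le a\,b^2(t,u)$ for all $t,u\in\oS$. If
$\mathcal R_n(\oS)<\eps^2/64$, then
\[
n\ge\frac{n^\star(\eps)-2\eps^{-2}}{6a}.
\]
The assumption holds with $a=4\kappa^2$ when all the eigenvalues of the elements of
$\oS$ lie in $[1/(\kappa d),\kappa/d]$.
\end{prop}

For convex models no such assumption is needed when $n$ is large.

\begin{prop}\label{prop-assouad}
If $\oS$ is convex of affine dimension $p\ge1$, then
\[
\frac p{256}\le\liminf_{n\to\infty}n\,\mathcal R_n(\oS)\le
\sup_{n\ge1}n\,\mathcal R_n(\oS)\le Cp .
\]
\end{prop}

\section{Working with several models}\label{MS}
Let $(\oS_m)_{m\in\mathcal M}$ be a finite collection of models, and let $n_m^\star$
be the function \eqref{eq-nstar} for $\oS_m$. Choose $\eps_m$ and $L_m\ge0$ such that
\[
n\ge c_0\,n_m^\star(\eps_m),\qquad\sum_{m\in\mathcal M}e^{-L_m}\le1 .
\]
Let $T_m$ be a maximal subset of $\oS_m$ with mutual distances larger than
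$2\eps_m$. We shall see that it is finite. Let $T$ be the disjoint union of the
$T_m$, and let $\pi(t)$ be proportional to $e^{-L_m}$ for $t\in T_m$.

\begin{thm}\label{thm-sel}
For this prior and all $\gs$,
\begin{equation}\label{eq-sel}
\eta_\pi^2(\gs)\le\min_{m\in\mathcal M}
\Bigl[4b^2(\gs,\oS_m)+17\eps_m^2+\frac{2L_m}{\gamma n}\Bigr].
\end{equation}
Consequently, for all $\grho$ and $\gs$,
\[
\E_{\grho}\bigl[b^2(\gs,\widehat t\,)\bigr]\le
C\min_{m\in\mathcal M}\Bigl[b^2(\gs,\oS_m)+\eps_m^2+\frac{L_m}{n}\Bigr]
+Cw^2(\grho,\gs).
\]
\end{thm}

Theorem~\ref{thm-lecam} is the case of one model with $L_m=0$. In that case
\eqref{eq-gentle} and \eqref{eq-sel} also give $nw^2(\grho',s)\le C(1+D)$ when
$\grho=s^{\otimes n}$ with $s\in\oS$, as announced in the introduction.

As a first example, let $t_1,\dots,t_p$ be arbitrary states. For a nonempty
$m\subset\{1,\dots,p\}$, let $\oS_m$ be the convex hull of $\{t_j,\,j\in m\}$ and
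$L_m=|m|\log(e^2p/|m|)$. By Proposition~\ref{prop-dim}, we obtain the sparse
aggregation bound
\[
\E_{s^{\otimes n}}\bigl[b^2(s,\widehat t\,)\bigr]\le
C\min_m\Bigl[b^2(s,\oS_m)+\frac{|m|\log(ep/|m|)}{n}\Bigr].
\]

As a second example, let $\oS_k$ be the set of states of rank at most $k$ on
$\mathbb{C}^d$ and $L_k=k$. If $\lambda_1\ge\lambda_2\ge\cdots$ are the eigenvalues
of $s$, truncating and renormalizing $s$ shows that
$b^2(s,\oS_k)\le2\sum_{i>k}\lambda_i$. A single measurement therefore achieves
\[
\E_{s^{\otimes n}}\bigl[b^2(s,\widehat t\,)\bigr]\le
C\min_{1\le k\le d}\Bigl[\sum_{i>k}\lambda_i+\frac{kd}{n}\Bigr].
\]
For a given $k$, a related result on principal components is due to Pelecanos
\emph{et al.}\ (2026).

\section{Proof of Theorem~\ref{thm-main}}
Fix $\gs$, and write $\ell(t)=nb^2(\gs,t)$ and $G=n\eta_\pi^2(\gs)$. We work on
$\mathcal K=(\cH\otimes\cH)^{\otimes n}$, extending the operators on
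$\cH^{\otimes n}$ by the identity on the auxiliary factors. We first bound the
weights in terms of $\sN$. We then write the measurement as an isometry and show
that it creates a disturbance much smaller than its risk. Finally we bound the risk
in terms of the disturbance.

\subsection{Operator inequalities}
\begin{lem}\label{lem-op}
For all $t,u\in T$,
\begin{align}
\Psi_{tu}&\preceq11\,\ell(t)-\ell(u)/32+162\,\sN,\label{eq-o1}\\
\sum_k\bigl(\psi^{(k)}_{tu}\bigr)^2&\preceq10\,[\ell(t)+\ell(u)]+2\,\sN,
\label{eq-o2}\\
\exp[2\beta\Psi_{tu}]&\preceq
\exp\bigl[\beta\bigl(23\,\ell(t)-\ell(u)/32+325\,\sN\bigr)\bigr].\label{eq-o3}
\end{align}
\end{lem}

\begin{proof}
Fix $k$ and write $g=\psi^{(k)}_{tu}$, $Q=Q_k$, $x=b(s_k,t_k)$, $y=b(s_k,u_k)$,
$e=\Tr(s_k\psi_{t_ku_k})$ and $v=\Tr(s_k\psi_{t_ku_k}^2)$. We have
$(I-Q)g(I-Q)=e(I-Q)$ and $\|g(I-Q)\|^2=v$. Since $\|g\|\le1$ and $|e|\le1$, any
vector $\phi$ satisfies
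\begin{align*}
\langle\phi,g\phi\rangle&\le e\|\phi\|^2+2\sqrt v\,\|\phi\|\|Q\phi\|+2\|Q\phi\|^2
\le(e+v/160)\|\phi\|^2+162\|Q\phi\|^2,\\
\|g\phi\|^2&\le2v\|\phi\|^2+2\|Q\phi\|^2 .
\end{align*}
By Proposition~\ref{prop-test}, it follows that
\[
g\preceq11x^2-y^2/32+162\,Q,\qquad g^2\preceq10(x^2+y^2)+2Q .
\]
Summing over $k$ gives \eqref{eq-o1} and \eqref{eq-o2}. Since $40\beta\le1/32$, we
also get
\[
e^{2\beta g}\preceq1+2\beta g+4\beta^2g^2
\preceq1+\beta(23x^2-y^2/32+325\,Q)
\preceq\exp\bigl[\beta(23x^2-y^2/32+325\,Q)\bigr].
\]
Tensor products preserve inequalities between positive operators, whence
\eqref{eq-o3}.
\end{proof}

We shall use that $\log x$ is operator monotone and operator concave, and that
$x\log x$ is operator convex (Bhatia, 1997, Chapter~V). Let $(Y_t)_{t\in T}$ be
bounded, positive and invertible, and let $Y=\sum_t\pi(t)Y_t$. Since
$\pi\ge Z\pi_{\gs}$,
\begin{equation}\label{eq-J1}
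\log Y\succeq\log Z+\sum_t\pi_{\gs}(t)\log Y_t .
\end{equation}
Since $Y$ is also the $\pi_{\gs}$-average of the operators
$Ze^{\gamma\ell(t)}Y_t$,
\begin{equation}\label{eq-J2}
Y\log Y\preceq\sum_t\pi(t)\,Y_t\bigl[\log Y_t+\gamma\ell(t)+\log Z\bigr].
\end{equation}

Apply \eqref{eq-J1} to $A_t$, then use $\Psi_{tu}=-\Psi_{ut}$ and \eqref{eq-o1}.
This gives
\begin{equation}\label{eq-Alow}
\log A_t\succeq\log Z+\beta\bigl[\ell(t)/16-22G-324\,\sN\bigr].
\end{equation}
By \eqref{eq-o3} and $\gamma\le\beta/32$, we have
$A_t\preceq Z\exp[\beta(23\ell(t)+325\sN)]$. Take logarithms and apply
\eqref{eq-J1} to $W$, with $\log W_t=-\frac12\log A_t$. This gives
\begin{equation}\label{eq-Wlow}
2\log W\succeq\log Z-\beta\bigl[23G+325\,\sN\bigr].
\end{equation}

\subsection{The measurement as an isometry}
Let $\nu$ be the multiple of $\lambda^{-1/2}d\lambda$ on $(0,\infty)$ such that
$\int(x+\lambda)^{-1}d\nu(\lambda)=x^{-1/2}$ for all $x>0$. Differentiating in $x$
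and subtracting, we get
\begin{equation}\label{eq-nu}
\int\frac{x}{(x+\lambda)^2}\,d\nu(\lambda)
=\int\frac{\lambda}{(x+\lambda)^2}\,d\nu(\lambda)=\frac{1}{2\sqrt x}.
\end{equation}
Add a symbol $\circ$ to $T$. For $t\in T$ and $\lambda>0$, define
$B_{t\lambda}:\mathcal K\to\bigoplus_{u\in T\cup\{\circ\}}\mathcal K$ by its
components
\[
\sqrt{\pi(u)}\,\exp[\beta\Psi_{tu}]\quad(u\in T),\qquad\quad
\sqrt\lambda\quad(u=\circ).
\]
Then $B_{t\lambda}^*B_{t\lambda}=A_t+\lambda$. Set
$F_{t\lambda}=B_{t\lambda}(A_t+\lambda)^{-1}$, so that
$F_{t\lambda}^*F_{t\lambda}=(A_t+\lambda)^{-1}$.

Let $K$ be the operator with components $\sqrt{\pi(t)}\,F_{t\lambda}$. It takes its
values in the space of $\mathcal K$-valued square integrable functions of
$(t,\lambda,u)$, with the measure $\nu$ on $\lambda$ and counting measures on $t$
and $u$. By the definition of $\nu$, we have $K^*K=W$. Finally, let $V$ have
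components
\[
V_\mu=K(W+\mu)^{-1},\qquad\mu>0,
\]
with the Lebesgue measure on $\mu$. Then $V$ is an isometry. Applying $V$ and
reading the index $t$ implements the measurement $(M_t)$. This is the
implementation referred to in the theorem. It involves neither $\gs$ nor the
auxiliary factors.

Fix a unit vector $\Omega\in\mathcal K$ and let $\Phi=V\Omega$. With
$\chi_\mu=(W+\mu)^{-1}\Omega$ and $y=y_{\mu t\lambda}=(A_t+\lambda)^{-1}\chi_\mu$,
the components of $\Phi$ are
\[
\Phi(\mu,t,\lambda,u)=\sqrt{\pi(t)\pi(u)}\,\exp[\beta\Psi_{tu}]\,y,\qquad
\Phi(\mu,t,\lambda,\circ)=\sqrt{\pi(t)\lambda}\;y .
\]
Let $\Phi^\circ$ and $\Phi^\bullet$ be the restrictions of $\sqrt2\,\Phi$ to
$u=\circ$ and to $u\in T$. By \eqref{eq-nu} both are unit vectors, and under both
of them the index $t$ has the law $\langle\Omega,M_t\Omega\rangle$. We write
$\langle\cdot\rangle_\circ$ and $\langle\cdot\rangle_\bullet$ for the expectations
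in these two vectors of an operator on $\mathcal K$, which may depend on $t$ and
$u$. Set
\[
R=\langle\ell(t)\rangle_\circ=\langle\ell(t)\rangle_\bullet,\qquad
R'=\langle\ell(u)\rangle_\bullet,\qquad
N_0=\langle\Omega,\sN\Omega\rangle,\qquad
N=\langle\Phi,\sN\Phi\rangle .
\]
Note that $\langle\sN\rangle_\circ+\langle\sN\rangle_\bullet=2N$.

\subsection{The disturbance is small compared to the risk}
Let $J_k$ be the operator which multiplies the component $(\mu,t,\lambda,u)$ by
$\beta\psi^{(k)}_{tu}$ when $u\in T$, and by $0$ when $u=\circ$. It is self-adjoint
with norm at most $\beta$. For $\tau\in[0,1]$, let $V(\tau)$ be the isometry
obtained by the same construction when every $\psi^{(k)}_{tu}$ is multiplied by
$\tau$, for this one value of $k$. Thus $V(1)=V$, and $V(0)$ acts trivially on the
$k$-th system.

\begin{lem}\label{lem-der}
We have $\frac{d}{d\tau}V_\mu(\tau)=\Theta_\mu(\tau)\,J_k\,V_\mu(\tau)$, where
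$\Theta_\mu(\tau)$ is self-adjoint with norm at most one.
\end{lem}

\begin{proof}
We denote derivatives by dots and drop the indices $k,t,\lambda$. The terms of
$\Psi_{tu}$ commute with each other, hence $\dot B=JB$ and
$(B^*B)^{\boldsymbol\cdot}=2B^*JB$. Let $P=B(B^*B)^{-1}B^*$ be the orthogonal
projector onto the range of $B$. From $F=B(B^*B)^{-1}$ and $F^*F=(B^*B)^{-1}$ we get
\[
\dot F=(I-2P)JF,\qquad(F^*F)^{\boldsymbol\cdot}=-2F^*JF .
\]
Let $P$ now stand for the direct integral of these projectors over $(t,\lambda)$.
Then $\dot K=(I-2P)JK$ and $\dot W=-2K^*JK$. Differentiation under the integral is
justified by the bound $\|F_{t\lambda}\|^2\le(e^{-2\beta n}+\lambda)^{-1}$, which is
$\nu$-integrable and uniform in $\tau$. It follows that
\[
\dot V_\mu=\dot K(W+\mu)^{-1}-K(W+\mu)^{-1}\dot W(W+\mu)^{-1}
=\bigl[I-2P+2K(W+\mu)^{-1}K^*\bigr]JV_\mu .
\]
Since $PK=K$ and $K^*K=W$, we have $0\preceq K(W+\mu)^{-1}K^*\preceq P$. The
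operator in brackets therefore lies between $-I$ and $I$.
\end{proof}

Let $\delta=\sup_\tau\|V(\tau)\Omega-\Phi\|$. By Lemma~\ref{lem-der} and
Minkowski's inequality,
\[
\delta\le\int_0^1\|J_kV(\tau)\Omega\|\,d\tau\le\|J_k\Phi\|+\beta\delta .
\]
The isometry $V(0)$ commutes with $Q_k$, hence
\[
\|Q_k\Phi\|\le\|Q_kV(0)\Omega\|+\delta\le\|Q_k\Omega\|+\frac{\|J_k\Phi\|}{1-\beta}.
\]
By \eqref{eq-o2},
\[
\sum_k\|J_k\Phi\|^2
=\frac{\beta^2}{2}\Bigl\langle\sum_k\bigl(\psi^{(k)}_{tu}\bigr)^2\Bigr\rangle_\bullet
\le\beta^2\bigl[5(R+R')+2N\bigr].
\]
Squaring the previous inequality and summing over $k$, we conclude that
\begin{equation}\label{eq-N}
N\le2N_0+11\beta^2\,(R+R'+N).
\end{equation}

\subsection{The risk is controlled by the disturbance}
We estimate $\Lambda=\langle\log A_t\rangle_\circ$ in three ways. By \eqref{eq-nu},
it can be written as
\begin{equation}\label{eq-Lam}
\Lambda=\sum_t\pi(t)\int\langle\chi_\mu,W_t\log A_t\,\chi_\mu\rangle\,d\mu
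=2\sum_t\pi(t)\iint\langle y,A_t\log A_t\,y\rangle\,d\nu\,d\mu .
\end{equation}
First, \eqref{eq-Alow} gives
\begin{equation}\label{eq-L1}
\Lambda\ge\log Z+\beta\bigl[R/16-22G-324\langle\sN\rangle_\circ\bigr].
\end{equation}

Next, apply \eqref{eq-J2} to the family $(W_t)$, evaluate it at $\chi_\mu$ and
integrate in $\mu$. The left-hand side becomes
$\langle\Omega,\log W\,\Omega\rangle$. By the first expression in \eqref{eq-Lam},
the right-hand side becomes $-\Lambda/2+\gamma R+\log Z$. Using \eqref{eq-Wlow}, we
get
\begin{equation}\label{eq-L2}
\Lambda\le\log Z+2\gamma R+\beta\,[23G+325N_0].
\end{equation}

Finally, for fixed $t$, apply \eqref{eq-J2} to the family
$(\exp[2\beta\Psi_{tu}])_{u\in T}$, whose $\pi$-average is $A_t$. Evaluate it at $y$,
multiply by $2\pi(t)$, sum over $t$ and integrate in $\lambda$ and $\mu$. By the
second expression in \eqref{eq-Lam} and then by \eqref{eq-o1},
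\begin{equation}\label{eq-L3}
\Lambda\le\log Z+\gamma R'+2\beta\langle\Psi_{tu}\rangle_\bullet
\le\log Z+\gamma R'+\beta\bigl[22R-R'/16+324\langle\sN\rangle_\bullet\bigr].
\end{equation}

Recall that $\gamma=\beta/64$. When we compare \eqref{eq-L1} with \eqref{eq-L2} and
with \eqref{eq-L3}, the terms $\log Z$ cancel and we obtain
\[
\frac{R}{32}\le45G+648N+325N_0,\qquad\frac{3R'}{64}\le22R+22G+648N .
\]
Hence
\begin{equation}\label{eq-R}
R\le1440\,G+20736\,N+10400\,N_0,\qquad R'\le470\,(R+G)+13824\,N,
\end{equation}
and therefore $R+R'+N\le10^7(G+N+N_0)$. Since $\beta=10^{-5}$, inequality
\eqref{eq-N} becomes $N\le2N_0+0.011\,(G+N+N_0)$. Together with \eqref{eq-R}, this
gives
\[
N\le3N_0+G/80,\qquad R\le2\cdot10^3\,G+10^5N_0 .
\]

The quantities $R$, $N$ and $N_0$ are linear in $|\Omega\rangle\langle\Omega|$, so
both inequalities extend to any state $\omega$ on $\mathcal K$. If $\omega$ has
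marginal $\grho$, then $R=n\,\E_{\grho}[b^2(\gs,\widehat t\,)]$. Moreover, the state
left on $\mathcal K$ by $V$ has marginal $\grho'$, so that $N\ge nw^2(\grho',\gs)$.
Taking the infimum over $\omega$ proves \eqref{eq-main} and \eqref{eq-gentle}.\qed

\section{Remaining proofs}
\subsection{Proof of Proposition~\ref{prop-test}}
Assume first that $t$ and $u$ have the same finite-dimensional support. Exchanging
them replaces $\Gamma$ by $\Gamma^{-1}$, so $\psi_{ut}=-\psi_{tu}$. Write
$g=\psi_{tu}$, $X=t^{1/2}$, $Y=\Gamma X$, $\Sigma=Y+X$ and $\Delta=Y-X$. Then
$YY^*=u$ and $g\Sigma=\Delta$. The operator $X^*Y=(t^{1/2}ut^{1/2})^{1/2}$ is
positive with trace $\|u^{1/2}t^{1/2}\|_1$. For the Hilbert--Schmidt inner product,
it follows that $\langle\Sigma,\Delta\rangle=0$ and that $z=\|\Delta\|_2$ equals
$b(t,u)$. Since $X=(\Sigma-\Delta)/2$ and $\|g\|\le1$,
\[
\|gX\|_2=\tfrac12\|\Delta-g\Delta\|_2\le z,\qquad
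4\langle X,gX\rangle=-2z^2+\langle\Delta,g\Delta\rangle\le-z^2 .
\]
Let $x=b(s,t)$ and $y=b(s,u)$. If $UU^*=s$, then $\Tr(sg)=\langle U,gU\rangle$ and
$\Tr(sg^2)=\|gU\|_2^2$. Writing $U=X+(U-X)$ and using \eqref{eq-uhl}, we get
\[
\Tr(sg)\le-z^2/4+2xz+x^2\le9x^2-z^2/8,\qquad\Tr(sg^2)\le(z+x)^2 .
\]
The two inequalities of the proposition follow from $z^2\ge y^2/2-x^2$ and
$z\le x+y$.

For a general pair $t\ne u$, choose $t_j\to t$ and $u_j\to u$ in trace norm, where
$t_j$ and $u_j$ have the same finite-dimensional support. Let $\psi_{tu}$ be a limit
point of $(\psi_{t_ju_j})$ in the weak operator topology, and set
$\psi_{ut}=-\psi_{tu}$. On the unit ball, $g\mapsto\Tr(sg)$ is weakly continuous and
$g\mapsto\|gs^{1/2}\|_2$ is weakly lower semicontinuous. The inequalities therefore
pass to the limit, for both orders of the pair. For $t=u$, take $\psi_{tt}=0$.\qed

\subsection{Proof of Theorems~\ref{thm-lecam} and~\ref{thm-sel}}
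Fix $m$ and drop it from the notation. Let $T'\subset\oS$ have mutual distances
larger than $2\eps$. We claim that, for all $\gs$ and all $j\ge0$,
\begin{equation}\label{eq-count}
\log\bigl|T'\cap\sB(\gs,2^j\eps)\bigr|\le\sum_{i=1}^jH(2^i\eps).
\end{equation}
For $j=0$ the ball contains at most one point of $T'$. For $j\ge1$, let
$r=2^j\eps$ and take a maximal subset of $T'\cap\sB(\gs,r)$ with mutual distances
larger than $r/2$. It has at most $e^{H(r)}$ points, and the balls of radius $r/2$
centred at these points cover $T'\cap\sB(\gs,r)$. The claim follows by induction.
Since $b\le\sqrt2$, it shows in particular that $T'$ is finite.

Set $a=\gamma n\eps^2$. The condition $n\ge c_0n^\star(\eps)$ implies that $a\ge32$
and that $H(r)\le\gamma nr^2/32$ for $r\ge\eps$. The right-hand side of
\eqref{eq-count} is then at most $4^ja/24$. Summing over dyadic shells, we get for
every $\gs$
\[
\sum_{t\in T'}e^{-\gamma nb^2(\gs,t)/2}\le
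1+\sum_{j\ge1}\exp\Bigl[\frac{4^ja}{24}-\frac{4^ja}{8}\Bigr]\le2 .
\]

Now write $\pi(t)=\kappa e^{-L_m}$ for $t\in T_m$. The last inequality gives
$Z(\gamma/2)\le2\kappa$, while
$Z(\gamma)\ge\kappa\exp[-L_m-\gamma nb^2(\gs,T_m)]$ for each $m$. By
\eqref{eq-eta},
\[
\eta_\pi^2(\gs)\le2b^2(\gs,T_m)+\frac{2(L_m+\log2)}{\gamma n}.
\]
The maximality of $T_m$ gives $b(\gs,T_m)\le b(\gs,\oS_m)+2\eps_m$, and
$2\log2\le\gamma n\eps_m^2$. This proves \eqref{eq-sel}. The risk bounds follow from
Theorem~\ref{thm-main}.\qed

\subsection{Proof of Proposition~\ref{prop-dim}}
Let $A\subset\oS$ be finite, with mutual distances in $(r/2,2r]$.

In the convex case, let $E$ be the convex hull of $A$ and $q\le p$ its dimension.
For $t\in A$, let $E_t=t+(E-t)/64$, which is a subset of $E$. Since $b^2(t,\cdot)$
is convex, it is at most $4r^2$ on $E$ and at most $r^2/16$ on $E_t$. The sets $E_t$
are therefore disjoint. Each has $64^{-q}$ times the $q$-dimensional volume of $E$,
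so $|A|\le64^p$.

For states of rank at most $k$, formula \eqref{eq-uhl} holds with $d\times k$
matrices and the infimum is attained. Fix $t\in A$ and such a matrix $X$ with
$XX^*=t$. Each $u\in A$ can be written $UU^*$ with $\|U-X\|_2\le2r$, and these
matrices $U$ have mutual distances larger than $r/2$. A comparison of volumes in
$\mathbb{R}^{2kd}$ gives $|A|\le9^{2kd}$.\qed

\subsection{Proof of Proposition~\ref{prop-fano}}
Let $\widehat s$ have maximal risk at most $\eps^2/64$. Let $r\ge\eps$, and let
$A\subset\oS$ be finite with mutual distances in $(r/2,2r]$. When the true state
lies in $A$, Markov's inequality shows that the point of $A$ closest to
$\widehat s$ is wrong with probability at most $1/4$. Under the uniform
distribution on $A$, the inequalities of Fano and Holevo give
\[
\tfrac34\log|A|-\log2\le n\max_{t,u\in A}\KL(t\|u)\le4anr^2 .
\]
Hence $1+H(r)\le6anr^2+2$, and $n^\star(\eps)\le6an+2\eps^{-2}$.

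For the last assertion, we use the standard bound
$\KL(t\|u)\le\Tr[(t-u)^2u^{-1}]$, which is at most $\kappa d\,\|t-u\|_2^2$. Choose
$X,U$ with $XX^*=t$, $UU^*=u$ and $\|X-U\|_2=b(t,u)$. Then
$t-u=X(X-U)^*+(X-U)U^*$, so that $\|t-u\|_2\le2\sqrt{\kappa/d}\;b(t,u)$.\qed

\subsection{Proof of Proposition~\ref{prop-assouad}}
The upper bound is Corollary~\ref{cor-conv}. For the lower bound, let $s$ lie in the
relative interior of $\oS$. All elements of $\oS$ are supported by the support of
$s$, so we may assume that $s$ is invertible. On invertible states, $b^2$ is
locally given by a Riemannian metric (H\"ubner, 1992). That is,
$b^2(t,u)=(1+o(1))\,q(t-u)$ as $t,u\to s$, for a positive definite quadratic form
$q$.

Let $\Delta_1,\dots,\Delta_p$ be a $q$-orthonormal basis of the direction space of
$\oS$. For $\theta\in\{0,1\}^p$, set
\[
s_\theta=s+(8n)^{-1/2}\sum_{j=1}^p\theta_j\Delta_j .
\]
For large $n$ these states lie in $\oS$ and, with $|\cdot|_1$ the Hamming distance,
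\[
\frac{|\theta-\theta'|_1}{16n}\le b^2(s_\theta,s_{\theta'})\le
\frac{|\theta-\theta'|_1}{4n}.
\]
If $|\theta-\theta'|_1=1$, it follows that
$\frac12\|s_\theta^{\otimes n}-s_{\theta'}^{\otimes n}\|_1\le1/2$. Each coordinate of
a uniformly distributed $\theta$ is therefore guessed wrongly with probability at
least $1/4$, whatever the measurement. Let $s_{\widehat\theta}$ be the vertex closest
to an estimator $\widehat s$. Then
$b(s_\theta,\widehat s\,)\ge b(s_\theta,s_{\widehat\theta})/2$, and the average risk
of $\widehat s$ is at least $\frac14\cdot\frac1{16n}\cdot\frac p4=p/(256n)$.\qed

\end{document}
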